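\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\def\dH{\dim_{\rm H}}
\def\dL{\dim_{\rm L}}
\def\bR{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cW{\mathcal{W}}
\def\fm{\mathfrak{m}}

\begin{document}

\title[Horseshoes and dimension]{Horseshoes and Hausdorff dimension\\ for repellers of surface maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff dimension of a repeller of a surface map is shown to be the supremum of the dimensions of Bernoulli measures on horseshoes, provided that the map is $C^\infty$, or that it is $C^1$ and the repeller is dominated. Without domination this variational principle fails in class $C^r$ for every finite $r$. We also prove Bowen's formula for every $C^2$ repeller on a surface which has no invariant $C^1$ field of one or two lines.
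\end{abstract}

\keywords{Horseshoes, non-conformal repellers, Hausdorff dimension, variational principle, dominated splitting}
\subjclass[2020]{37C45, 37D20, 37D25, 37D30, 28A80}
\maketitle

\section{Introduction}

Let $f$ be a $C^1$ map from an open subset of a smooth Riemannian surface $M$ into $M$. A compact set $\Lambda=f(\Lambda)$ is a \emph{repeller} if $f|_\Lambda$ is transitive, $df$ expands all vectors over $\Lambda$ by more than some $\kappa>1$, and $\Lambda$ contains every point whose forward orbit stays close to it. A \emph{horseshoe} in $\Lambda$ consists of a closed disc $B$ and contracting inverse branches $\phi_1,\ldots,\phi_N\colon B\to\inte B$ of iterates of $f$, with disjoint images, whose limit set $\Gamma=\bigcup_i\phi_i(\Gamma)$ lies in $\Lambda$. Its \emph{uniform measure} $\nu$ is the Bernoulli measure on $\Gamma$ with equal weights. The dimension $\dH\mu$ of a measure is the least Hausdorff dimension of a set of full measure. We work under one of the following hypotheses:
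\begin{itemize}
\item[(A1)] $f$ is $C^\infty$;
\item[(A2)] $f$ is $C^1$ and $\Lambda$ is \emph{dominated}, that is, there is a continuous cone field over $\Lambda$ which $df^{-1}$ maps strictly into itself.
\end{itemize}
The second condition means that the inverse limit of $\Lambda$ carries a dominated splitting.

\begin{theorem}\label{t:1}
Let $\Lambda$ be a repeller of a surface map $f$ satisfying (A1) or (A2). For every $\varepsilon>0$ there is a horseshoe in $\Lambda$ whose uniform measure satisfies $\dH\nu>\dH\Lambda-\varepsilon$. In particular,
\begin{equation}\label{e:vp}
\dH\Lambda=\sup\{\dH\mu\colon \mu\text{ ergodic for }f|_\Lambda\}.
\end{equation}
\end{theorem}

The approximation of a hyperbolic measure by horseshoes goes back to Katok~\cite{Kat}. Gelfert~\cite{Gel16} obtains it for entropy, pressure, and the unstable Jacobian, both for $C^{1+\alpha}$ diffeomorphisms and for dominated $C^1$ diffeomorphisms; see~\cite{Gel10,Yan} for non-invertible maps. One of the main uses of such results is in dimension theory, as in the work of Mendoza~\cite{Men} and S\'anchez-Salas~\cite{San}. For entropy and pressure, the variational principle allows one to pass from measures to the whole invariant set. Whether its analogue~\eqref{e:vp} holds for dimension is a basic problem of the subject, discussed in~\cite{GatPer,SchWei,BarGel}.

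The answer is positive for conformal repellers, by Ruelle~\cite{Rue} and Gatzouras and Peres~\cite{GatPer}. It is also positive for the affine carpets and sponges of Bedford~\cite{Bed}, McMullen~\cite{McM}, Lalley and Gatzouras~\cite{LalGat}, Kenyon and Peres~\cite{KenPer}, and Bara\'nski~\cite{Bar}, and for the skew products studied by Luzia~\cite{Luz}. Das and Simmons~\cite{DasSim} found an affine counterexample in dimension three. This left dimension two, where to our knowledge~\eqref{e:vp} was open even for dominated $C^\infty$ repellers. Theorem~\ref{t:1} assumes no bunching, transversality, or product structure. It does not assert that the supremum is attained.

\smallskip
In contrast with Katok's theorem, no finite amount of smoothness can replace domination.

\begin{theorem}\label{t:2}
For every integer $r\ge1$ and every $A>1$ there is a repeller $\Lambda$ of a $C^r$ map of the plane, conjugate to the full shift on four symbols, such that
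\[
\dH\Lambda>A\cdot\sup\{\dH\mu\colon \mu\text{ ergodic for }f|_\Lambda\}.
\]
\end{theorem}

As in~\cite{DasSim}, the excess dimension comes from orbits whose statistics oscillate along a geometric sequence of times. Here, however, the cause is nonlinear. The derivative is diagonal and locally constant on $\Lambda$, but pairs of points are contracted much less than tangent vectors.

\smallskip
For an ergodic measure with entropy $h$ and Lyapunov exponents $\lambda_1\le\lambda_2$ let
\[
\dL\mu\eqdef\min\Big\{\frac{h}{\lambda_1},\,1+\frac{h-\lambda_1}{\lambda_2}\Big\}.
\]
By~\cite{CaoFenHua}, $s(\Lambda)\eqdef\sup_\mu\dL\mu$ is the root of Bowen's equation for the sub-additive singular value potential. Every $C^1$ repeller satisfies
\begin{equation}\label{e:upper}
\dH\Lambda\le\overline{\dim}_{\rm B}\Lambda\le s(\Lambda);
\end{equation}
see~\cite{Fal,Zha,BanCaoHu} and, in this generality, Feng and Simon~\cite{FenSim}. On the way to Theorem~\ref{t:1} we show that equality can fail only in the presence of a rigid structure. A \emph{$C^1$ field of one or two lines} on $\Lambda$ is, locally, the restriction to $\Lambda$ of a $C^1$ line field or of an unordered pair of transverse $C^1$ line fields.

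\begin{theorem}\label{t:3}
Let $\Lambda$ be a repeller of a $C^2$ surface map with no invariant $C^1$ field of one or two lines. Then the conclusion of Theorem~\ref{t:1} holds and
\[
\dH\Lambda=\dim_{\rm B}\Lambda=s(\Lambda).
\]
\end{theorem}

The hypothesis holds, for instance, if the derivative along one periodic orbit has non-real eigenvalues and nonzero trace. For affine maps the corresponding theorem is due to B\'ar\'any, Hochman, and Rapaport~\cite{BarHocRap}. We follow their strategy, which rests on Hochman's inverse theorem~\cite{Hoc}. The reduction to dominated horseshoes is in the spirit of~\cite{MorShm,CaoPesZha}. Ren and Shen~\cite{RenShe} applied Hochman's method to the graphs of analytic Weierstrass-type functions. A remark at the end of the paper extends their dichotomy to class $C^2$.

\smallskip
Section~\ref{s:2} constructs horseshoes, from ergodic measures and from Frostman measures, and estimates their dimension. Section~\ref{s:3} contains the proofs of the three theorems.

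\section{Preliminaries}\label{s:2}

Logarithms, entropies, and exponents are taken in base $2$. The letters $c,C$ denote positive constants that may change from line to line. We use the standard properties of open expanding maps, see~\cite{PrzUrb}. In particular, the iterated preimages in $\Lambda$ of any point of $\Lambda$ are dense in $\Lambda$.

\subsection{Horseshoes from ergodic measures}

Let $D^*$ be the upper limit of $\dH\nu$ over horseshoes in $\Lambda$ as $\diam B\to0$. In all our constructions the disc can be taken arbitrarily small. Spreading $\nu$ along the orbit segments of the branches gives an ergodic measure of the same dimension. So Theorem~\ref{t:1} follows from the inequality $D^*\ge\dH\Lambda$.

For a word $w=w_1\ldots w_k$ put $\phi_w=\phi_{w_1}\circ\cdots\circ\phi_{w_k}$, and call $\phi_w(\Gamma)$ a \emph{cylinder of level $k$}.

\begin{lemma}\label{l:mass}
Suppose that each branch of a horseshoe multiplies all distances in $\Gamma$ by at least $2^{-Y}$, or that each multiplies the lengths of all tangent vectors by at least $2^{-Y}$. Then there is $c\in(0,1)$ such that every subset of $\Gamma$ of diameter at most $c2^{-kY}$ lies in one cylinder of level $k$. In particular, $\dH\nu\ge(\log N)/Y$.
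\end{lemma}

\begin{proof}
In the first case use that the cylinders of level one are at positive distance from each other. In the second, $\phi_w(B)$ contains the $c2^{-kY}$-neighborhood of $\phi_w(\Gamma)$ when $|w|=k$. The last claim is the mass distribution principle.
\end{proof}

A horseshoe is \emph{dominated} if, in some chart in which $B$ is convex, every $d\phi_i$ maps the nonzero vectors of the cone $\cC\eqdef\{(e_1,e_2)\colon|e_2|\le|e_1|\}$ into $\inte\cC$. The next lemma is a form of Katok's theorem (compare~\cite{AviCroWil,CaoPesZha,Gel10}).

\begin{lemma}\label{l:katok}
Let $f$ be $C^2$, let $\mu$ be an ergodic measure on $\Lambda$ with entropy $h>0$ and exponents $\lambda_1\le\lambda_2$, and let $\eta>0$. For some $n$ there is a horseshoe made of at least $2^{n(h-\eta)}$ inverse branches of $f^n$ with the following properties.
\begin{itemize}
\item[\emph{1.}] $|\det d\phi_i|=2^{-n(\lambda_1+\lambda_2\pm\eta)}$ on $B$.
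\item[\emph{2.}] If $\lambda_1=\lambda_2$, then $d\phi_i$ multiplies all lengths by $2^{-n(\lambda_1\pm\eta)}$.
\item[\emph{3.}] If $\lambda_1<\lambda_2$, then the horseshoe is dominated and the same estimate holds for vectors in $\cC$. If moreover the Oseledets direction of $\lambda_1$ agrees almost everywhere with a continuous line field $\xi$, then $\xi\subset\cC$ on $\Lambda\cap B$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\gamma>0$. On the natural extension, the Oseledets--Pesin reduction gives $\gamma$-tempered linear coordinates in which $df$ has singular values $2^{\lambda_1\pm\gamma}$ and $2^{\lambda_2\pm\gamma}$, and is diagonal if $\lambda_1<\lambda_2$. Take a set of positive measure on which the constants of temperedness and the Brin--Katok estimate of Bowen balls are uniform. Inside it take a set $G$ of positive measure on which the coordinates are nearly constant, and which projects into the middle half of a very small disc $B$.

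For infinitely many $n$ the measure of $G\cap f^{-n}G$ is bounded below. The points of this set then determine at least $2^{n(h-2\gamma)}$ distinct inverse branches $B\to\inte B$ of $f^n$, and these have disjoint images. Along such a branch the $j$th preimage of $B$ has diameter at most $\kappa^{-j}\diam B$, while the coordinates there have distortion at most $C2^{2\gamma j}$. So in these coordinates the derivative at every step differs by $O(\diam B)$ from its value on the reference orbit. This implies all the claims.
\end{proof}

\subsection{Horseshoes from Frostman measures}

Fix $\rho>0$ so small that all inverse branches along orbits in $\Lambda$ are defined on discs of radius $2\rho$, contract by $\kappa^{-1}$ at each step, and send points of $\Lambda$ to points of $\Lambda$. Take a Markov partition $\{R_i\}$ of $\Lambda$ of diameter much smaller than $\rho$, and discs $B_i$ of radius $\rho$ centered in $R_i$. Let $\Sigma$ be the associated one-sided shift. We regard functions on $\Lambda$ as functions on $\Sigma$.

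For $\omega\in\Sigma$ let $\phi_{\omega,n}\colon B_{\omega_n}\to B_{\omega_0}$ be the inverse branch of $f^n$ along $\omega$, and put $R_{\omega,n}=\phi_{\omega,n}(R_{\omega_n})$. For all $i,j$ fix one branch $\psi_{ij}\colon B_i\to B_j$ of this kind. The \emph{closed branch} of $(\omega,n)$ is
\[
\bar\phi_{\omega,n}\eqdef\phi_{\omega,n}\circ\psi_{\omega_0\omega_n}\colon B_{\omega_0}\to\inte B_{\omega_0}.
\]

Let $0<D<\dH\Lambda$. By Frostman's lemma there is a probability $\fm$ on $\Sigma$ whose projection gives mass at most $C(\diam S)^D$ to every set $S\subset\Lambda$. Put
\[
I_n(\omega)\eqdef-\log\fm([\omega_0\ldots\omega_n]).
\]
By the Borel--Cantelli lemma, $I_n=O(n)$ almost everywhere.

\begin{lemma}\label{l:select}
Let $G_n\subset\Sigma$ be Borel sets with $\fm(\limsup G_n)>0$. On each $G_n$ consider a bounded number of Borel functions with values in $[-Cn,Cn]$, one of which is $I_n$. For infinitely many $n$ there is a horseshoe made of closed branches $\bar\phi_{\omega,n}$, $\omega\in G_n$, on which the integer parts of these functions are constant and $\log N\ge I_n-O(\log n)$.
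\end{lemma}

\begin{proof}
We have $\fm(G_n)\ge n^{-2}$ infinitely often. On a subset of measure $n^{-O(1)}$ the integer parts and the symbols $\omega_0,\omega_n$ are constant. This subset meets at least $n^{-O(1)}2^{I_n}$ cylinders $[\omega_0\ldots\omega_n]$. Choose one of its points in each. The corresponding closed branches are distinct inverse branches of the same iterate on the same disc, so their images are disjoint.
\end{proof}

From now on $X_n$ and $Y_n$ denote Birkhoff sums of positive continuous functions on $\Lambda$.

\begin{lemma}\label{l:conf}
Suppose that for every $\eta>0$ and all $\omega$ in a set of positive measure there are infinitely many $n$ such that $\phi_{\omega,n}$ multiplies all distances in $R_{\omega_n}$ by $2^{-X_n(\omega)\pm\eta n}$. Then $D^*\ge D$.
\end{lemma}

\begin{proof}
At these times $I_n\ge D(X_n-\eta n)-C$. Apply Lemmas~\ref{l:select} and~\ref{l:mass} and let $\eta\to0$.
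\end{proof}

\subsection{Two rates of expansion}

The following lemma is the main counting argument. The choice of times by an upper limit is modeled on the treatment of carpets in~\cite{McM,KenPer,DasSim}.

\begin{lemma}\label{l:two}
Let $G\subset\Sigma$ have positive measure and suppose that $Y_n-X_n\ge cn-C$ on $G$. Suppose that for every small $\eta>0$ and all large $n$ one can single out certain pairs of points in each $R_i$, called \emph{horizontal}, so that the following holds for $\omega\in G$, with $C$ independent of $\eta$ and $n$.
\begin{itemize}
\item[\emph{1.}] If $\eta n\le k\le n$, then $\diam R_{\omega,k}\le2^{-X_k+C\eta n}$, and every pair in $R_{\omega,k}$ at distance greater than $2^{-Y_k+C\eta n}$ is horizontal.
\item[\emph{2.}] $\bar\phi_{\omega,n}$ multiplies all distances in $R_{\omega_0}$ by at least $2^{-Y_n-C\eta n}$.
\item[\emph{3.}] $\bar\phi_{\omega,n}$ maps horizontal pairs to horizontal pairs and multiplies their distance by at least $2^{-X_n-C\eta n}$.
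\end{itemize}
Then $D^*\ge D$.
\end{lemma}

\begin{proof}
Shrinking $G$, assume that $I_n\le Cn$ on $G$ for $n\ge1$. For $\omega\in G$ let $n^-$ be the largest $k$ with $Y_k\le X_n$. Then $Y_{n^-}=X_n+O(1)$, and $cn\le n^-\le(1-c)n$ for all $n$ beyond some fixed bound. Put $A_n=0$ below this bound, and beyond it define
\[
A_n\eqdef I_n-DX_n+A_{n^-}.
\]
Thus $A_n=O(n)$. Taking $n$ with $A_n/Y_n$ close to its upper limit, we find infinitely many $n$ for which
\begin{equation}\label{e:time}
\frac{I_n-A_n}{X_n}+\frac{A_n}{Y_n}=D-\frac{A_{n^-}}{X_n}+\frac{A_n}{Y_n}\ge D-\eta.
\end{equation}
For such $n$ put $n_0=n$ and $n_{j+1}=n_j^-$, and stop at the last term $n_J\ge\eta n$. Then $J=O(|\log\eta|)$ and $n_J=O(\eta n)$. By Lemma~\ref{l:select} we get, for some large $n$, a horseshoe whose branches satisfy~\eqref{e:time} and share the numbers $J$ and $n_j$ and the integer parts of $I_{n_j},X_{n_j},Y_{n_j},A_{n_j}$. Write $X,Y,A$ for the integer parts of $X_n,Y_n,A_n$.

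We claim that, with $\varepsilon=O(\eta|\log\eta|)$,
\begin{itemize}
\item[$(*)$] a set $S\subset\Gamma$ in which every horizontal pair has distance at most $2^{-X}$ meets at most $2^{A+\varepsilon n}$ cylinders of level one.
\end{itemize}
Consider the words $\omega_0\ldots\omega_n$ of the cylinders which meet $S$. They have at most $2^{C\eta n}$ prefixes $\omega_0\ldots\omega_{n_J}$. Fix $j<J$ and a prefix $\omega_0\ldots\omega_{n_{j+1}}$. By item 1,
\[
\diam(S\cap R_{\omega,n_{j+1}})\le\max\{2^{-X},2^{-Y_{n_{j+1}}+C\eta n}\}\le2^{-X_{n_j}+C\eta n}.
\]
By item 1 again, the sets $R_{\omega,n_j}$ belonging to the extensions of this prefix all lie in one set of diameter $2^{-X_{n_j}+C\eta n}$. Each extension has $\fm$-measure comparable to $2^{-I_{n_j}}$. By the Frostman bound there are at most $2^{I_{n_j}-DX_{n_j}+C\eta n}$ extensions. Since $\sum_{j<J}(I_{n_j}-DX_{n_j})=A+O(\eta n)$, multiplying these bounds proves $(*)$.

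Let $X'=X+C\eta n$ and $Y'=Y+C\eta n$, with $C$ large enough for items 2 and 3. Let $S\subset\Gamma$ have diameter at most $c2^{-kY'}$, and put $l=\lfloor kY'/X'\rfloor$. By Lemma~\ref{l:mass}, $S$ lies in one cylinder of level $k$. If $w$ is a word with $k\le|w|<l$, then by item 3 the horizontal pairs in $\Gamma\cap\phi_w^{-1}(S)$ have distance at most $2^{|w|X'-kY'}\le2^{-X}$. So $(*)$ applies at each of these levels, and
\[
\nu(S)\le N^{-l}\,2^{(l-k)(A+\varepsilon n)}.
\]
The mass distribution principle and~\eqref{e:time} give
\[
\dH\nu\ge\frac{\log N}{X'}-(A+\varepsilon n)\Big(\frac1{X'}-\frac1{Y'}\Big)\ge D-O(\varepsilon).\qedhere
\]
\end{proof}

\subsection{Entropy of projections}

In this subsection we fix a dominated horseshoe of class $C^2$ with $N\ge2$. Let $\pi$ be the first coordinate and put
\[
X(w)\eqdef-\log\max_B\|d(\pi\circ\phi_w)\|,\qquad \pi_w\eqdef2^{X(w)}\,\pi\circ\phi_w.
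\]
The maps $\phi_i$ contract $B$, and their derivatives contract the projective metrics of $\cC$ and of its dual cone. Hence the usual distortion argument gives the following facts. The differentials $d\pi_w$ are uniformly Lipschitz. The numbers $\|d\phi_w\|$ and $|d(\pi\circ\phi_w)e|$, for unit vectors $e\in\cC$, are uniformly comparable to $2^{-X(w)}$ on $B$. Moreover,
\[
X(uw)=X(u)+X(w)+O(1),\qquad c|w|-C\le X(w)\le C|w|.
\]

Let $z$ be a random point with law $\nu$, and let $\lambda_1<\lambda_2$ be the exponents of $\nu$ for the return map. Let $\cW_s$ be the set of words with $X(w)\ge s$ which have no proper prefix with this property. We can write $z=\phi_{w_s}(z')$, where $w_s\in\cW_s$, and $z'$ has law $\nu$ and is independent of $w_s$. We have $X(w_s)=s+O(1)$, and the entropy of $w_s$ is
\begin{equation}\label{e:beta}
H(w_s)=\mathbb E|w_s|\log N=\beta s+o(s),\qquad\beta\eqdef(\log N)/\lambda_1.
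\end{equation}

For a real or planar random variable $Z$, let $H_s(Z)$ be its entropy with respect to the dyadic partition of mesh $2^{-s}$, and put $H_{s,t}=H_t-H_s$ for integers $s\le t$. Conditioning does not increase $H_{s,t}$. Translating $Z$, rescaling it by a bounded factor, or perturbing it by $O(2^{-t})$ changes $H_s$ and $H_t$ by $O(1)$. Put
\[
F(m)\eqdef\inf_uH_m(\pi_u(z)),
\]
the infimum being over all words. Conditioning on $w_s$, as in~\cite{HocShm}, we get
\begin{equation}\label{e:super}
H_{s,s+m}(\pi_u(z))\ge H_m\big(\pi_{uw_s}(z')\mid w_s\big)-C\ge F(m)-C.
\end{equation}
Thus $F-C$ is superadditive and $\alpha\eqdef\lim F(m)/m\in[0,1]$ exists.

We use Hochman's inverse theorem~\cite[Theorem 2.7]{Hoc} in the following averaged form. \emph{For all $\eta>0$ and $l\ge1$ there is $\delta_0>0$ such that the following holds for large $m$. If $T,Z$ are independent, take values in $[0,1]$, and satisfy $H_m(T+Z)<H_m(Z)+\delta_0m$, then for all but $\eta m$ of the indices $1\le k\le m$ we have $H_{k,k+l}(Z)\ge(1-\eta)l$ or $H_{k,k+l}(T)\le\eta l$.}

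\begin{lemma}\label{l:growth}
Suppose that $\alpha<1$, and let $t$ range over a fixed compact subset of $(0,\infty)$. For every $\varepsilon>0$ there is $\delta\in(0,1)$ such that
\[
H_m(T+t\pi_u(z))\ge F(m)+\delta\big(H_m(T)-\varepsilon m\big)-O(1)
\]
for all large $m$, all words $u$, and all $T$ which are independent of $z$ and take values in an interval of length one.
\end{lemma}

\begin{proof}
Put $Z=t\pi_u(z)$. After translating and rescaling, both variables lie in $[0,1]$. We have $H_m(T+Z)\ge H_m(Z)-O(1)\ge F(m)-O(1)$, so we may assume that $H_m(T)>\varepsilon m$. Take $\eta$ much smaller than $\varepsilon(1-\alpha)$. By~\eqref{e:super} there is $l$ with $H_{k,k+l}(Z)\ge(\alpha-\eta)l$ for all $k$, $u$, and $t$. Let $\delta_0$ be given by Hochman's theorem.

If $H_m(T+Z)\ge H_m(Z)+\delta_0m$ we are done. Otherwise the theorem applies. Since $\sum_{k\le m}H_{k,k+l}=lH_m+O(l^2)$, its first alternative holds for at least $(\varepsilon-3\eta)m$ indices. Hence
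\[
\frac{H_m(Z)}m\ge\alpha-\eta+(\varepsilon-3\eta)(1-\alpha)-o(1)\ge\alpha+\frac{\varepsilon(1-\alpha)}2,
\]
and the claim follows again.
\end{proof}

We call the horseshoe \emph{twisting} if every nonzero tangent vector at a point of $B$ is mapped into $\inte\cC$ by some $d\phi_i$.

\begin{lemma}\label{l:twist}
If the horseshoe is twisting, then
\[
\dH\nu\ge\dL\nu=\min\Big\{\frac{\log N}{\lambda_1},\,1+\frac{\log N-\lambda_1}{\lambda_2}\Big\}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: separation.} Say that a word $v$ \emph{turns} a pair $a\ne b$ in $B$ if $\phi_v(a)-\phi_v(b)\in\cC$. In that case every word $u$ ending in $v$ turns the pair, and
\[
|\pi_u(a)-\pi_u(b)|\ge c2^{-C|v|}|a-b|.
\]
A pair becomes short after boundedly many letters are applied, and every short pair is turned by some letter. So a uniformly random word of length $j$ fails to turn a given pair with probability at most $C2^{-cj}$.

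For $y\in\Gamma$ there are at most $2^{Cn}$ points $\phi_w(y)$, $w\in\cW_n$, and they are $2^{-Cn}$-separated. If $j$ is a large enough multiple of $n$, a random word of length $j$ turns all their pairs with probability at least $1-2^{-n}$.

When $s$ is large in terms of $n$, the word $w_s$ has at least $j$ letters. It ends in a given word $v$ of length $j$ with probability at most $CN^{-j}$. Indeed, $w_s=v'v$ forces $X(v')=s-X(v)+O(1)$, and each infinite sequence has boundedly many such prefixes $v'$.

Call a word $u$ \emph{good} if, for a set of $y$ of $\nu$-measure at least $1-1/n$, the numbers $\pi_u(\phi_w(y))$, $w\in\cW_n$, are more than $2^{-qn}$ apart. By Markov's inequality, there is an integer $q\ge2$ with the following property. For large $n$, all $s\ge s_0(n)$, and every word $u_0$, the word $u_0w_s$ is good with probability at least $1/2$.

\smallskip
\emph{Step 2: $\alpha\ge\min\{1,\beta\}$.} Suppose not. Take $\delta$ from Lemma~\ref{l:growth} for $\varepsilon=(\beta-\alpha)/(4q)$. Choose $m$ large and then a much larger multiple $n$ of $m$. Let $u$ be good and put $Z=\pi_u(z)$. Write $z=\phi_w(y)$ with $w\in\cW_n$. By~\eqref{e:beta},
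\[
H_{qn}(Z\mid y)\ge\beta n-o(n).
\]

The functions $2^nd(\pi_u\circ\phi_v)$, $v\in\cW_n$, are uniformly bounded and uniformly Lipschitz. So we can divide $\cW_n$ into $O_m(1)$ classes within which they differ by at most $2^{-m}$. Choose a representative in each class, and let $v$ represent the class of $w$.

Given $k\ge n$, write $y=\phi_{w'}(z')$ with $w'\in\cW_{k-n}$. Fix $z_0\in B$ and put
\[
T=(\pi_u\circ\phi_w-\pi_u\circ\phi_v)(\phi_{w'}(z_0)).
\]
The function in the first parentheses has Lipschitz constant at most $2^{-n-m}$, and $\diam\phi_{w'}(B)=O(2^{n-k})$. Therefore
\begin{equation}\label{e:linear}
Z=T+t2^{-k}\pi_{uvw'}(z')+O(2^{-k-m}),
\end{equation}
where $t=t(u,v,w')$ is bounded away from $0$ and $\infty$.

Given $v$ and $w'$, the variable $T$ depends only on $w$ and so is independent of $z'$. Condition also on $\lfloor2^kT\rfloor$ and apply Lemma~\ref{l:growth}. This gives
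\[
H_{k,k+m}(Z)\ge F(m)+\delta\big(H_{k,k+m}(T\mid v,w')-\varepsilon m\big)-O(1).
\]
By~\eqref{e:linear} and the independence of $w$ and $y$,
\[
H_{k,k+m}(T\mid v,w')=H_{k,k+m}(Z\mid v,y)+O(1).
\]
The errors here do not depend on $m$. As $v$ takes $O_m(1)$ values, we also have
\[
H_{n,qn}(Z\mid v,y)\ge\beta n-H_n(Z)-o(n).
\]
Summing over $k=n,n+m,\ldots,qn-m$, we obtain
\[
H_{qn}(Z)\ge(1-\delta)H_n(Z)+\delta(\beta-\varepsilon q)n+(q-1)n\,\frac{F(m)-O(1)}m-o(n).
\]
Since $H_n(Z)\ge\alpha n-o(n)$, this is at least $(\alpha+\delta')qn$, where $\delta'=\delta(\beta-\alpha)/(2q)$.

For words which are not good we still have the lower bound $F(qn)=\alpha qn+o(n)$. So Step 1 and~\eqref{e:super} give
\[
H_{s,s+qn}(\pi_{u_0}(z))\ge(\alpha+\delta'/3)qn
\]
for all $u_0$ and all $s\ge s_0(n)$. Summing over an arithmetic progression of values of $s$ yields $\alpha\ge\alpha+\delta'/3$, a contradiction.

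\smallskip
\emph{Step 3: dimension.} With suitable signs, the maps
\[
(x,t)\mapsto\Big(\phi_i^{-1}(x),\frac{3i\pm t}{3N+3}\Big),\qquad(x,t)\in\phi_i(B)\times[0,1],
\]
extend to a single $C^2$ diffeomorphism of the three-sphere. The uniform Bernoulli measure of this diffeomorphism has $\nu$ as its conditional measure on local unstable manifolds. By Ledrappier and Young~\cite{LedYou}, such conditional measures have an almost everywhere constant pointwise dimension. Hence $\dH\nu=\lim H_s(z)/s$, see~\cite{You}.

Now let $w$ consist of the first $n$ letters of $z$, and put $s=\lceil(\lambda_2+\eta)n\rceil$. With probability tending to one, $X(w)=\lambda_1n+o(n)$ and $\phi_w(B)$ contains the ball of radius $2^{-s+1}$ about $z$. In that event the dyadic cell of $z$ determines $w$. Hence
\[
H_s(z)\ge H(w)+H_s(\pi(z)\mid w)-o(n)\ge n\log N+\alpha(s-\lambda_1n)-o(n).
\]
Letting $n\to\infty$ and $\eta\to0$, we get $\lambda_2\dH\nu\ge\log N+\alpha(\lambda_2-\lambda_1)$. By Step 2 this proves the lemma.
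\end{proof}

\subsection{Invariant line fields}

\begin{lemma}\label{l:lines}
Let $f$ be $C^r$, where $r=2$ or $r=\infty$, and let $\mu$ be an ergodic measure on $\Lambda$ with $\dL\mu>D^*$. Then $\mu$ has two distinct exponents, and there is an invariant field $E$ of one or two lines on $\Lambda$, given locally by the kernels of the differentials of $C^r$ submersions. If the Oseledets direction of the smaller exponent is given by a continuous invariant line field $\xi$, then $E$ can be chosen to contain a line different from $\xi$.
\end{lemma}

\begin{proof}
Lemmas~\ref{l:mass} and~\ref{l:katok} exclude equal exponents. So Lemma~\ref{l:katok} gives a dominated horseshoe with $\dL\nu$ as close to $\dL\mu$ as we wish. We choose it so close, and with so small a disc $B$, that $\dL\nu$ exceeds the supremum of the dimensions of the uniform measures of all horseshoes with disc $B$.

Let $p$ be the fixed point of $\phi=\phi_1$. The eigenvalues of $d\phi_p$ satisfy $|\tau'|<|\tau|<1$, and the only invariant line in $\cC$ is spanned by an eigenvector $e\in\inte\cC$ of $\tau$. Let $\ell$ be the affine function with $\ell(p)=0$, $d\ell\circ d\phi_p=\tau\,d\ell$, and $d\ell(e)=1$. The function $\ell\circ\phi-\tau\ell$ vanishes at $p$ together with its differential. Also $\|\phi^k-p\|_{C^j}=O((|\tau|+\varepsilon)^k)$ for each finite $j\le r$ and each $\varepsilon>0$. Hence $\tau^{-k}\ell\circ\phi^k$ converges in $C^r$ to a function $g$ on $B$. It satisfies $g\circ\phi=\tau g$ and $dg_p=d\ell$, so it is a submersion. The same estimate for the other eigenvalue shows that
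\begin{equation}\label{e:koenigs}
\tau^{-k}d\phi^k\to dg(\cdot)\,e\quad\text{uniformly on }B.
\end{equation}

For $x\in\Lambda$ let $E(x)$ be the set of all lines $df^n(\ker dg_{x'})$, where $n\ge0$, $x'\in\Lambda\cap\inte B$, and $f^n(x')=x$. Each of them extends to nearby points as $\ker d(g\circ\psi)$, where $\psi$ is an inverse branch. Moreover, $df(E(x))\subset E(f(x))$. So for every $k$ the set of points with at least $k$ lines is open and forward invariant, and therefore empty or all of $\Lambda$. If no point has three lines, $E$ is the required field. It contains $\ker dg_p$, while $\xi_p=\bR e$ by item 3 of Lemma~\ref{l:katok}.

It remains to exclude that $E(p)$ contains three lines. In that case two of them, say $\ker d(g\circ\psi_j)_p$ for $j=1,2$, differ from $\bR e$. By~\eqref{e:koenigs}, for large $l$ the kernels of $d(g\circ\psi_j\circ\phi^l)$, $j=1,2$, are distinct and lie outside $\cC$ at every point of $B$. By~\eqref{e:koenigs} again, for large $k$ the maps
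\[
\theta_j=\phi^k\circ\psi_j\circ\phi^l
\]
send $\cC$ strictly into itself, and every nonzero vector is sent into $\inte\cC$ by one of them.

In the horseshoe $\{\phi_w\colon|w|=n\}$ replace two branches $\phi_{v_1},\phi_{v_2}$ by $\phi_{v_1}\circ\theta_1$ and $\phi_{v_2}\circ\theta_2$. The result is a twisting horseshoe with $N^n$ branches. Its exponents are $n$ times those of $\nu$, up to $o(n)$. For large $n$, Lemma~\ref{l:twist} contradicts the choice of $\nu$ and $B$.
\end{proof}

Now let $f$ be $C^\infty$. Call a line field on $\Lambda$ \emph{smooth} if it is locally the kernel of the differential of a $C^\infty$ submersion. Given a smooth invariant line field $\xi$, put
\[
Y_n=\log\|df^n|_\xi\|,\quad X_n=\log|\det df^n|-Y_n,\quad M_n=\max_{0\le j\le n}(X_j-Y_j).
\]
Taking $\rho$ small, choose charts $(x,y)$ around the discs $B_i$ in which $\xi=\ker dx$ on $\Lambda$. If there is a second smooth invariant line field transverse to $\xi$, arrange that it equals $\ker dy$. The next lemma says that pairs of points then behave like tangent vectors. This is the only step which needs infinitely many derivatives.

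\begin{lemma}\label{l:chord}
Assume that no nonempty relatively open subset of $\Lambda$ lies in a smooth curve. Let $\eta,K>0$, let $n$ be large, and let $k\le2n$. If $a,b\in R_{\omega_k}$ are at distance at most $\kappa^{-\eta n}$, then in the above charts $\phi_{\omega,k}(a)-\phi_{\omega,k}(b)=S(a-b)$, where the matrix $S$ satisfies
\[
|S_{11}|\asymp2^{-X_k},\quad|S_{22}|\asymp2^{-Y_k},\quad|S_{12}|\le2^{-Kn},\quad|S_{21}|\le Cn2^{M_k-X_k}.
\]
If there is a second line field as above, then also $|S_{21}|\le2^{-Kn}$.
\end{lemma}

\begin{proof}
If a smooth function on an open set vanishes at the points of $\Lambda$, then so does its gradient, since otherwise a piece of $\Lambda$ would lie in a curve. By induction all its derivatives vanish on $\Lambda$. This applies to the upper right entry of the derivative of each inverse branch of $f$.

Let $S$ be the product of the averages of these derivatives over the $k$ segments which join corresponding preimages of $a$ and $b$. The segments have endpoints in $\Lambda$ and length $O(\kappa^{-\eta n})$. So the upper right entry of each factor is $O(2^{-K'n})$ for every $K'$. The factors are bounded, so erasing these entries changes the product by at most $2^{-K''n}$, with $K''$ as large as we wish.

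By bounded distortion, the product of the remaining triangular matrices has diagonal entries comparable to $2^{-X_k}$ and $2^{-Y_k}$. Its lower left entry is at most $C\sum_{j<k}2^{-Y_j-(X_k-X_j)}$. With a second line field, the lower left entries can be erased as well.
\end{proof}

Any pair in $R_{\omega_k}$ satisfies the hypothesis of the lemma after $\lceil\eta n\rceil$ backward steps. These steps change the logarithms of distances, and the numbers $X_k,Y_k,M_k$, by $O(\eta n)$. We will apply the lemma to arbitrary pairs in this way.

\section{Proofs}\label{s:3}

\begin{proof}[Proof of Theorem~\ref{t:1} assuming (A2)]
The cone field contains in its interior a continuous invariant line field $E$, which attracts the cones under backward iteration. Put $X_n=\log\|df^n|_E\|$ and $Y_n=\log|\det df^n|-X_n$. By domination, $Y_n-X_n\ge cn-C$ on $\Lambda$.

Call a pair $a,b$ horizontal if the vector $\exp_a^{-1}(b)$ lies in the cone at $a$. Under an inverse branch of $f$ this vector is transformed by $df^{-1}$, with a relative error that tends to zero with $d(a,b)$. So if $\rho$ is small, inverse branches preserve horizontality.

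Follow a pair along a branch $\phi_{\omega,k}$, $k\le2n$. Its length decreases exponentially. While it is not horizontal, its length is comparable to its component normal to $E$. That component contracts at the rate given by $Y$, up to errors tending to zero. Once the pair is horizontal, its direction tends to $E$ and it contracts at the rate given by $X$. So its length is multiplied altogether by
\[
2^{-X_j-(Y_k-Y_j)+o(n)}
\]
for some $0\le j\le k$, uniformly, and $j=0$ if the final pair is not horizontal. For an initially horizontal pair $j=k$.

This factor lies between $2^{-Y_k-o(n)}$ and $2^{-X_k+o(n)}$. So the hypotheses of Lemma~\ref{l:two} hold with $G=\Sigma$, and $D^*\ge D$ for every $D<\dH\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1} assuming (A1)]
Suppose that $D^*<D<\dH\Lambda$.

If a relatively open piece of $\Lambda$ lies in a smooth curve, then this is so near every point of $\Lambda$. Each $\phi_{\omega,n}$ then multiplies distances in $\Lambda$ by $2^{-X_n+o(n)}$, where $X_n$ is the logarithm of the derivative along these curves. This contradicts Lemma~\ref{l:conf}. So Lemma~\ref{l:chord} is available.

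By~\eqref{e:upper} and Lemma~\ref{l:lines} there is a smooth invariant field of one or two lines. A field of two lines defines a double cover of a neighborhood of $\Lambda$, and $f$ lifts to a $C^\infty$ map near the preimage of $\Lambda$. This preimage has dense periodic points. So it is a union of at most two repellers, each projecting onto $\Lambda$, and on them the two lines become invariant line fields. Horseshoes with small discs project to horseshoes. Thus our standing assumptions persist in the cover, and we may suppose that $\Lambda$ has a smooth invariant line field $\xi$. Put
\[
\Delta(\omega)=\limsup_{n\to\infty}\frac{X_n(\omega)-Y_n(\omega)}n.
\]

\emph{Step 1: $\Delta\ge0$ almost everywhere.} Otherwise $Y_n-X_n\ge cn-C$ on a set $G$ of positive measure, and $M_n$ is bounded on $G$. Call a pair with difference $(x,y)$ horizontal if its distance is at most $\kappa^{-\eta n}$ and $|y|\le2^{\eta n}|x|$. We check the hypotheses of Lemma~\ref{l:two}, using Lemma~\ref{l:chord} with $K$ large.

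For $\eta n\le k\le n$, the difference of a pair in $R_{\omega,k}$ satisfies
\[
|x|\le2^{-X_k+C\eta n},\qquad|y|\le Cn|x|+2^{-Y_k+C\eta n}.
\]
This gives item 1. Item 2 follows from $\|S^{-1}\|=\|S\|/|\det S|\le Cn2^{Y_k}$. A horizontal pair with difference $(x,y)$ is mapped by $\bar\phi_{\omega,n}$ to a pair with difference $(x',y')$, where
\[
|x'|\asymp2^{-X_n}|x|,\qquad|y'|\le C\big(n+2^{\eta n+X_n-Y_n}\big)|x'|\le2^{\eta n}|x'|.
\]
This gives item 3. So $D^*\ge D$, a contradiction.

\smallskip
\emph{Step 2: there is no other smooth invariant line field.} The set where such a field agrees with $\xi$ is closed and contains all preimages in $\Lambda$ of its points, so it is empty. The second field is therefore transverse to $\xi$. Applying Step 1 to it gives $\liminf(X_n-Y_n)/n\le0$ almost everywhere. As $X_n-Y_n$ has bounded increments, almost every $\omega$ has a sequence of times along which $X_n-Y_n=o(n)$. At these times the last part of Lemma~\ref{l:chord} shows that $\phi_{\omega,n}$ multiplies distances by $2^{-X_n+o(n)}$. This contradicts Lemma~\ref{l:conf}. The same argument applies in any double cover of $\Lambda$ as above.

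\smallskip
\emph{Step 3: $\Delta>0$ almost everywhere.} If $\Delta(\omega)=0$, then $M_n=o(n)$, and $X_n-Y_n=o(n)$ along a sequence of times. If this happened with positive probability, Lemmas~\ref{l:chord} and~\ref{l:conf} would again give $D^*\ge D$.

\smallskip
\emph{Step 4: conclusion.} By Step 3 there are $c>0$ and a set of positive measure on which
\[
M_n=X_n-Y_n\ge cn
\]
for infinitely many $n$. For such $n$, Lemma~\ref{l:chord} places $R_{\omega,n}$ in a rectangle with sides $2^{-X_n+o(n)}$ and $2^{-Y_n+o(n)}$. Cover it by one large square, or by $2^{X_n-Y_n+o(n)}$ small ones. The Frostman bound gives
\[
I_n\ge\max\{DY_n,\;Y_n+(D-1)X_n\}-o(n).
\]

Apply Lemma~\ref{l:select} to the functions $I_n,X_n,Y_n$. For the return map, the uniform measure of the resulting horseshoe has entropy at least $I_n-o(n)$. Since $\xi$ is invariant, its exponents are $Y_n+O(1)$ along $\xi$ and $X_n+O(1)$ on the quotient. The associated ergodic measure $\mu$ of $f$ therefore satisfies $\dL\mu\ge D-o(1)>D^*$, and $\xi$ is the direction of its smaller exponent.

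By Lemma~\ref{l:lines} there is a smooth invariant line field different from $\xi$, on $\Lambda$ or on a double cover. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
Put $Q=2^5$ and $K=r+1$. Let $\varrho$ be a large integer and put $L=K^5\varrho^3$. We use the four symbols $(i,b)$, where $i\in\{1,2\}$ is the \emph{type} and $b\in\{0,1\}$ is the \emph{bit}. The type other than $i$ is denoted by $i'$. A one-sided sequence $\omega$ splits into maximal runs of constant type. Let $\ell_1,\ell_2,\ell_3$ be the lengths of the first three runs, where a missing run has length $\infty$. Let $b_0,b_1,\ldots$ be the bits of $\omega$.

\smallskip
\emph{Step 1: the set.} With the convention $Q^{-\infty}=0$, put
\begin{align*}
u_1(\omega)&=4\,Q^{-K\ell_2}&&\text{if }\ell_1=1,\\
u_2(\omega)&=8\,b_0\,Q^{-K^3\ell_2}&&\text{if }\ell_1\le\ell_2,\\
u_3(\omega)&=16\sum_{k=1}^{\ell_2}b_k\,Q^{-K^5\ell_3-k}&&\text{if }\ell_1=1\text{ and }\ell_2\le\ell_3\le\varrho\ell_2<\infty.
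\end{align*}
Let each $u_t$ vanish when its condition fails. The function $u=u_1+u_2+u_3$ is continuous. Define a continuous map $z=(x_1,x_2)$ from the shift space to $\bR^2$ by requiring, when $\omega_0$ has type $i$,
\begin{equation}\label{e:rec}
x_i(\omega)=u(\omega)+Q^{-1}x_i(\sigma\omega),\qquad x_{i'}(\omega)=1+b_0+Q^{-L}x_{i'}(\sigma\omega).
\end{equation}
Let $\Lambda$ be the image of $z$.

Expand the coordinates in base $Q$, so that position $p$ carries the weight $Q^{-p}$. In $x_i$ a symbol of type $i$ occupies one position. A symbol $(i',b)$ occupies $L$ positions and contributes a \emph{mark} $1+b$ at the first of them.

Consider the terms $u_t$ produced by a run of type $i$. As $L>K^5\varrho$, they contribute only at positions occupied by the next run. Each position receives each of the values $4$, $8$, $16$ at most once. Hence all digits are at most $30$, there are no carries, and every contribution can be read off from its digit. The marks alone determine $\omega$, so $z$ is injective. Moreover,
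\begin{equation}\label{e:digits}
|z(\omega)-z(\omega')|\asymp Q^{-p},
\end{equation}
where $p$ is the first position at which the expansions differ in some coordinate.

If $\omega_0$ has type $i$, the expansion of $x_i$ gives the following information.
\begin{itemize}
\item[(a)] The first mark is at position $\ell_1$.
\item[(b)] If $\ell_2<\infty$, the first contribution $4$ is at position $\ell_1-1+K\ell_2$. Otherwise there is none.
\item[(c)] If $\ell_1\le\ell_2<\infty$, the bits $b_j$, $j<\ell_1$, are given by the contributions $8$ at the positions $j+K^3\ell_2$.
\end{itemize}

\smallskip
\emph{Step 2: the map.} Let $a$ be a symbol and suppose that $u_t(a\omega)\ne0$. We claim that there is $p$ such that $u_t(a\omega)\le16\,Q^{-Kp}$ and such that the digits of $z(\omega)$ up to position $p$ determine $u_t(a\omega)$. Let $\ell_1,\ell_2,\ell_3$ be the run lengths of $a\omega$.
\begin{itemize}
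\item For $t=1$, by (a) we can take $p=\ell_2$.
\item For $t=2$, by (a) and (b) we can take $p=(K+1)\ell_2\le K^2\ell_2$.
\item For $t=3$, by (a), (b), and (c) we can take $p=(K^3+1)\ell_3\le K^4\ell_3$.
\end{itemize}
Consequently, if $u_t(a\omega)\ne u_t(a\omega')$, then by~\eqref{e:digits} both numbers are at most $C|z(\omega)-z(\omega')|^K$. Therefore
\[
|u(a\omega)-u(a\omega')|\le C\,|z(\omega)-z(\omega')|^{r+1}.
\]
By Whitney's extension theorem, $z(\omega)\mapsto u(a\omega)$ extends to a $C^r$ function on $\bR^2$ whose derivatives of orders $1,\ldots,r$ vanish on $\Lambda$.

So~\eqref{e:rec} defines $C^r$ maps $\phi_a$ with $\phi_a(z(\omega))=z(a\omega)$. On $\Lambda$ they are injective, and their derivatives are diagonal with entries $Q^{-1}$ and $Q^{-L}$. Hence they are locally contracting embeddings of a neighborhood of $\Lambda$. The compact sets $\phi_a(\Lambda)$ are disjoint, and we put $f=\phi_a^{-1}$ near each of them. Then $f|_\Lambda$ is conjugate to the full shift. Since the $\phi_a$ contract the distance to $\Lambda$, every forward orbit which stays near $\Lambda$ lies in $\Lambda$. Thus $\Lambda$ is a repeller.

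\smallskip
\emph{Step 3: ergodic measures.} Let $\mu$ be ergodic, fix $i$, and let $\theta$ be the frequency of type $i'$. If $\theta=0$ then $x_i=0$ almost surely. If $\theta=1$ then $x_i$ lies almost surely in a set of box dimension $1/(5L)$.

Let $0<\theta<1$. Almost surely, the run containing time $n$ and the next two runs have length $o(n)$. The first $n$ symbols occupy $(1-\theta+\theta L)n+o(n)$ positions of $x_i$. The digits at these positions are determined by the following data up to time $n+o(n)$: the types, the bits of type $i'$, and the bits of those symbols of type $i$ at which $\ell_1\le\ell_2$. The number of the latter symbols in a run is at most the length of the next run, so their total number is at most $\theta n+o(n)$.

By Egorov's theorem these estimates are uniform on a set of measure greater than $1/2$. On this set the data take at most $2^{n\theta\log(4e/\theta)+o(n)}$ values. So the image of this set under $x_i$ has upper box dimension at most
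\[
\frac{\theta\log(4e/\theta)}{5\max\{1,\theta L\}}\le\frac{\log(4eL)}{5L}.
\]
Intersect the sets obtained for $i=1,2$. The intersection has positive measure, so the union of its forward images has full measure. Hence
\begin{equation}\label{e:small}
\dH\mu\le\frac{2\log(4eL)}{5L}.
\end{equation}

\smallskip
\emph{Step 4: the dimension of $\Lambda$.} Consider random sequences with independent fair bits whose runs have the lengths $\varrho^j$, $j\ge0$. Let run $j$ have type $i$. The runs $0,\ldots,j$ occupy at most $2\varrho^j+2L\varrho^{j-1}$ positions of $x_i$. At the last symbol of run $j$, the term $u_3$ writes all $\varrho^{j+1}$ bits of run $j+1$ into $x_i$, at positions not exceeding
\[
2\varrho^j+2L\varrho^{j-1}+K^5\varrho^{j+2}+\varrho^{j+1}\le4K^5\varrho^{j+2}\eqdef p_j.
\]
So for $p_j\le p<p_{j+1}$, any prescribed digits up to position $p$ occur with probability at most $2^{-\varrho^{j+1}}\le2^{-p/(4K^5\varrho^2)}$. By~\eqref{e:digits} and the mass distribution principle,
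\[
\dH\Lambda\ge\frac1{20K^5\varrho^2}=\frac{\varrho}{20L}.
\]
For large $\varrho$ this exceeds $A$ times the bound~\eqref{e:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
By Lemma~\ref{l:lines}, $\dL\mu\le D^*$ for every ergodic $\mu$. Hence $s(\Lambda)\le D^*\le\dH\Lambda$, and~\eqref{e:upper} completes the proof.
\end{proof}

\begin{remark*}
Let $\varphi\colon\bR/\mathbb Z\to\bR$ be $C^2$, let $b\ge2$ be an integer, and let $1/b<\lambda<1$. Then either $W(x)=\sum_{n\ge0}\lambda^n\varphi(b^nx)$ is $C^1$, or its graph has Hausdorff dimension $2+\log_b\lambda$. For analytic $\varphi$ this is due to Ren and Shen~\cite{RenShe}.

Indeed, the graph is a repeller of $(x,y)\mapsto(bx,(y-\varphi(x))/\lambda)$ with $s(\Lambda)=2+\log_b\lambda$, and the smaller exponent belongs to the vertical direction. Suppose that $\dH\Lambda<s(\Lambda)$. Then Lemma~\ref{l:lines} gives a continuous invariant field of one or two lines which is not the vertical field. The set where it contains the vertical line is closed and contains all preimages of its points, so it is empty or all of $\Lambda$. Hence the largest slope $t(x)$ of its non-vertical lines is continuous. By invariance, $t(x)=\varphi'(x)+\lambda b\,t(bx)$. So $t$ has mean zero, and one of its primitives satisfies $W_0(x)=\varphi(x)+\lambda W_0(bx)$. This forces $W=W_0\in C^1$.
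\end{remark*}

\begin{thebibliography}{99}

\bibitem{AviCroWil} A. Avila, S. Crovisier, and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. \textbf{379} (2021), 107496.

\bibitem{BanCaoHu} J. Ban, Y. Cao, and H. Hu, \emph{The dimensions of a non-conformal repeller and an average conformal repeller}, Trans. Amer. Math. Soc. \textbf{362} (2010), 727--751.

\bibitem{Bar} K. Bara\'nski, \emph{Hausdorff dimension of the limit sets of some planar geometric constructions}, Adv. Math. \textbf{210} (2007), 215--245.

\bibitem{BarHocRap} B. B\'ar\'any, M. Hochman, and A. Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. \textbf{216} (2019), 601--659.

\bibitem{BarGel} L. Barreira and K. Gelfert, \emph{Dimension estimates in smooth dynamics: a survey of recent results}, Ergodic Theory Dynam. Systems \textbf{31} (2011), 641--671.

\bibitem{Bed} T. Bedford, \emph{Crinkly curves, Markov partitions and dimension}, PhD thesis, University of Warwick, 1984.

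\bibitem{CaoFenHua} Y. Cao, D.-J. Feng, and W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. \textbf{20} (2008), 639--657.

\bibitem{CaoPesZha} Y. Cao, Ya. Pesin, and Y. Zhao, \emph{Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure}, Geom. Funct. Anal. \textbf{29} (2019), 1325--1368.

\bibitem{DasSim} T. Das and D. Simmons, \emph{The Hausdorff and dynamical dimensions of self-affine sponges: a dimension gap result}, Invent. Math. \textbf{210} (2017), 85--134.

\bibitem{Fal} K. Falconer, \emph{Bounded distortion and dimension for non-conformal repellers}, Math. Proc. Cambridge Philos. Soc. \textbf{115} (1994), 315--334.

\bibitem{FenSim} D.-J. Feng and K. Simon, \emph{Dimension estimates for $C^1$ iterated function systems and repellers. Part I}, Ergodic Theory Dynam. Systems \textbf{43} (2023), 2673--2706.

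\bibitem{GatPer} D. Gatzouras and Y. Peres, \emph{Invariant measures of full dimension for some expanding maps}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 147--167.

\bibitem{Gel10} K. Gelfert, \emph{Repellers for non-uniformly expanding maps with singular or critical points}, Bull. Braz. Math. Soc. \textbf{41} (2010), 237--257.

\bibitem{Gel16} K. Gelfert, \emph{Horseshoes for diffeomorphisms preserving hyperbolic measures}, Math. Z. \textbf{283} (2016), 685--701.

\bibitem{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem{HocShm} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. (2) \textbf{175} (2012), 1001--1059.

\bibitem{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980), 137--173.

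\bibitem{KenPer} R. Kenyon and Y. Peres, \emph{Measures of full dimension on affine-invariant sets}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 307--323.

\bibitem{LalGat} S. Lalley and D. Gatzouras, \emph{Hausdorff and box dimensions of certain self-affine fractals}, Indiana Univ. Math. J. \textbf{41} (1992), 533--568.

\bibitem{LedYou} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms. II}, Ann. of Math. (2) \textbf{122} (1985), 540--574.

\bibitem{Luz} N. Luzia, \emph{A variational principle for the dimension for a class of non-conformal repellers}, Ergodic Theory Dynam. Systems \textbf{26} (2006), 821--845.

\bibitem{McM} C. McMullen, \emph{The Hausdorff dimension of general Sierpi\'nski carpets}, Nagoya Math. J. \textbf{96} (1984), 1--9.

\bibitem{Men} L. Mendoza, \emph{Ergodic attractors for diffeomorphisms of surfaces}, J. London Math. Soc. (2) \textbf{37} (1988), 362--374.

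\bibitem{MorShm} I. Morris and P. Shmerkin, \emph{On equality of Hausdorff and affinity dimensions, via self-affine measures on positive subsystems}, Trans. Amer. Math. Soc. \textbf{371} (2019), 1547--1582.

\bibitem{PrzUrb} F. Przytycki and M. Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, London Math. Soc. Lecture Note Ser. 371, Cambridge University Press, 2010.

\bibitem{RenShe} H. Ren and W. Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. \textbf{226} (2021), 1057--1100.

\bibitem{Rue} D. Ruelle, \emph{Repellers for real analytic maps}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 99--107.

\bibitem{San} F. S\'anchez-Salas, \emph{Ergodic attractors as limits of hyperbolic horseshoes}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 571--589.

\bibitem{SchWei} J. Schmeling and H. Weiss, \emph{An overview of the dimension theory of dynamical systems}, Proc. Sympos. Pure Math. \textbf{69}, Amer. Math. Soc., 2001, 429--488.

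\bibitem{Yan} Y. Yang, \emph{Horseshoes for $C^{1+\alpha}$ mappings with hyperbolic measures}, arXiv:1411.6949.

\bibitem{You} L.-S. Young, \emph{Dimension, entropy and Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 109--124.

\bibitem{Zha} Y. Zhang, \emph{Dynamical upper bounds for Hausdorff dimension of invariant sets}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 739--756.

\end{thebibliography}

\end{document}
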